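\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

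\begin{document}

\title{\textbf{Reasonable bounds for polynomial configurations in general position}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove a quantitative form of the multidimensional polynomial Szemer\'edi theorem for configurations
\[x+P_1(n),\quad x+P_2(n),\quad\ldots,\quad x+P_k(n)\]
whose coefficients satisfy a general position condition. A subset of $[N]^d$ that avoids such a configuration has density $O(1/\log_m N)$, where $\log_m$ is the $m$-fold logarithm and $m$ depends only on $k$. The condition holds for every three-point polynomial configuration in every dimension. It also holds for a non-empty Zariski-open set of configurations in $\bbZ^2$ of each length and degree.

The main step is a finitary counterpart, for these polynomial averages, of Austin's description of characteristic factors as joins of isotropy factors and a nilfactor.
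\end{abstract}

\parskip 0pt

\tableofcontents

\parskip 7pt

\section{Introduction}

Let $P_1,\ldots,P_k:\bbZ\to\bbZ^d$ be distinct polynomials with integer coefficients and zero constant term. By the theorem of Bergelson and Leibman~\cite{BL}, a subset of $[N]^d$ that contains no $k$ distinct points of the form
\begin{equation}\label{eq:pattern}
x+P_1(n),\quad\ldots,\quad x+P_k(n)
\end{equation}
has density tending to $0$ as $N\to\infty$. Their proof is ergodic-theoretic and gives no rate. Following his work on arithmetic progressions, Gowers~\cite{Gow01} asked for \textbf{reasonable} bounds in the multidimensional and polynomial extensions of Szemer\'edi's theorem: bounds that save at least a fixed iterate of the logarithm.

For linear configurations, hypergraph regularity gives bounds of Ackermann type~\cite{Gow07}. Reasonable bounds were obtained for corners by Shkredov~\cite{Shk} (see~\cite{JLLOS} for a much stronger bound), and for L-shapes over finite fields by Peluse~\cite{PelL}. For nonlinear configurations in $\bbZ$ they have been proved for monomials of equal degree~\cite{Pre}, for polynomials of distinct degrees~\cite{PP,Pel}, and for a few other families~\cite{AS,BGS}. In higher dimensions the literature treats certain configurations with polynomials of distinct degrees along the coordinate axes~\cite{PPS,GMZ}, and corners whose side length is a polynomial with a simple integer root~\cite{KKL2} or a perfect power~\cite{PPC}. In these multidimensional configurations each point moves along a single line as $n$ varies. Here we allow the points to move along curves, and we allow any number of them.

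\begin{dfn}[General position]
Let $k\geq 3$. A list $q_1,\ldots,q_k\in\bbQ^2$ is \textbf{generic} if the differences $q_i-q_l$, $i<l$, are pairwise linearly independent. The polynomials $P_1,\ldots,P_k$ are in \textbf{general position} if, for each $j\geq 1$, the list of their $n^j$-coefficients is the image of a generic list under some affine map $\bbQ^2\to\bbQ^d$, not necessarily injective.
\end{dfn}

\begin{thm}[Reasonable bounds in general position]\label{thm:main}
For each $k\geq 3$ there is an $m$ with the following property. Let $P_1,\ldots,P_k:\bbZ\to\bbZ^d$ be as above and in general position. Then there is a constant $C$ such that, for all sufficiently large $N$, every $A\subseteq [N]^d$ with
\[|A|\geq \frac{CN^d}{\log_m N}\]
contains $k$ distinct points of the form~(\ref{eq:pattern}).
\end{thm}

Any list of three points is an affine image of a triangle. A list of distinct numbers $a_i$ is the projection of a generic list $(a_i,b_i)$, since the vector $(b_i)$ need only avoid finitely many hyperplanes. So we have the following special cases.

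\begin{cor}\label{cor:cases}
The conclusion of Theorem~\ref{thm:main} holds
\begin{enumerate}
\item for any three distinct integer polynomials $\bbZ\to\bbZ^d$ that vanish at $0$, in any dimension $d$;
\item when $d\leq 2$, for any $k$ and any bound on the degrees, provided the coefficients lie outside a proper algebraic subvariety;
\item for $P_i(n)=p(n)v_i$, where $v_1,\ldots,v_k\in\bbZ^2$ is generic and $p$ is any non-zero integer polynomial with $p(0)=0$. \qed
\end{enumerate}
\end{cor}

Where these cases overlap with the works cited above, the earlier bounds are stronger than ours. The gain is in the range of configurations.

Our starting point is Austin's paper~\cite{Aus}. It studies ergodic averages along three directions in general position in $\bbZ^2$, and uses them to analyse one quadratic average. After passing to an extension, the characteristic factors are joins of isotropy factors with a nilfactor of the whole action. The same two kinds of structure govern our proof.

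In Section~\ref{sec:control} we show that averages along~(\ref{eq:pattern}) are controlled by a box norm in which the subgroup joining two points of the configuration occurs only once, and all remaining directions are the whole group (Theorem~\ref{thm:control}). The former correspond to isotropy factors and the latter to the nilfactor. In Sections~\ref{sec:refine} and~\ref{sec:proof} we remove the nilpotent structure by passing to sub-grids. We then show that, for functions with only isotropy structure, the average along the configuration is close to its value at $n=0$. That value is bounded below by convexity.

Besides Weyl's estimates we use two substantial results: the box norm estimate of Kravitz, Kuca and Leng~\cite{KKL1}, and the inverse theorem of Leng, Sah and Sawhney~\cite{LSS1}. Several ideas are also borrowed.
\begin{itemize}
\item Our anti-uniform functions are relatives of Tao's uniformly almost periodic functions~\cite{Tao} and of Host's magic extensions~\cite{Host}.
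\item Section~\ref{sec:control} draws on degree lowering~\cite{PP,Pel}, concatenation~\cite{TZ} and the seminorm smoothing of Frantzikinakis and Kuca~\cite{FK}. It repeatedly hides functions inside a dual function, a device Manners calls stashing~\cite{Man}. Norms of the shape found there were studied by Leng~\cite{Leng}.
\item The lift to a simplex is the one used in deductions from removal lemmas~\cite{Sol}. Our regularity lemma is a weak one in the sense of Frieze and Kannan~\cite{FrKa}, proved by boosting in the spirit of~\cite{TTV}. The final convexity step is a variant of an inequality of Chu~\cite{Chu}.
\end{itemize}

\section{Some preliminary results on box norms}

\subsection{A universal model for the configuration}

\textbf{Notation}\quad We write $[N]=\{1,\ldots,N\}$ and $\e(t)=\exp(2\pi \mathrm{i}t)$. Also, $\exp_m$ is the $m$-fold exponential and $\C$ is complex conjugation. The polynomials are fixed from now on, with degrees at most $D$. Constants $C,c>0$ and implied constants may depend on them, and may change from line to line. \fin

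Let $R:=\bbZ^D$, regarded as a ring under coordinatewise operations, and put
\[\nu(n):=(n,n^2,\ldots,n^D)\in R,\qquad\hbox{so that}\quad \nu(r)\nu(n)=\nu(rn).\]
For each $j\leq D$ choose a generic list $q_{1j},\ldots,q_{kj}$ that maps affinely onto the list of $n^j$-coefficients. After an affine change of coordinates we may assume that $q_{1j}=0$ and that the $q_{ij}$ generate $\bbZ^2$. Let
\[V:=R^2\cong(\bbZ^2)^D,\qquad p_i:=(q_{ij})_{j\leq D}\in V.\]
Then $p_1=0$, and there is a homomorphism $\Pi:V\to\bbZ^d$ with
\begin{equation}\label{eq:Pi}
\Pi(\nu(n)p_i)=P_i(n)-P_1(n).
\end{equation}
We will work with the configurations $(y+\nu(n)p_i)_i$ in $V$. Unlike the original ones, they are preserved by the dilations $y\mapsto\nu(r)y$.

An \textbf{edge} is a two-element subset $e=\{i,l\}$ of $[k]$. We set
\[H_e=H_{il}:=R\,(p_l-p_i)\leq V.\]

\subsection{Anti-uniform functions}

\begin{dfn}\label{dfn:A}
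Let $Y$ be an Abelian group and $\cH=(H_1,\ldots,H_m)$ a non-empty list of subgroups, repetitions being allowed. Then $\A(\cH)$ consists of the functions
\[\Theta(y)=\E_{z\in Z}\prod_{a=1}^m b_a(y,z)\]
of the following kind. The space $Z$ is a finite probability space with commuting measure-preserving actions $(h,z)\mapsto h\cdot_a z$ of the groups $H_a$. The \textbf{pieces} $b_a:Y\times Z\to\bbC$ are $1$-bounded, and
\[b_a(y+h,h\cdot_a z)=b_a(y,z)\qquad\hbox{for all}\ h\in H_a.\]
\end{dfn}

The following properties are immediate, and will be used without comment.
\begin{itemize}
\item The class $\A(\cH)$ contains the constants of modulus at most $1$. It is closed under translation, conjugation and products (for products, use the diagonal actions on $Z\times Z'$).
\item It grows if a subgroup is shrunk or the list is lengthened. Hence $\A(\cH)\cdot\A(\cK)\subseteq\A(\cH,\cK)$.
\item If $\pi:Y'\to Y$ is a homomorphism with $\pi(H'_a)\leq H_a$ for all $a$, then $\A(\cH)\circ\pi\subseteq\A(\cH')$.
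\end{itemize}

\begin{lem}\label{lem:CS}
Let $\Theta\in\A(H_1,\ldots,H_m)$, and let $\rho$ and $\rho_a$ be finitely supported probability measures on $Y$ and $H_a$. Suppose that translation by any $h_1+\cdots+h_m$ with $h_a\in\mathrm{supp}\,\rho_a$ moves $\rho$ by at most $\eps$ in total variation. Then every $1$-bounded $f$ satisfies
\[\big|\E_{y\sim\rho}f(y)\Theta(y)\big|^{2^m}\leq\E_{y\sim\rho}\,\E_{h^0_a,h^1_a\sim\rho_a}\prod_{\omega\in\{0,1\}^m}\C^{|\omega|}f\Big(y+\sum_a h_a^{\omega_a}\Big)+O_m(\eps).\]
\end{lem}

\textbf{Proof}\quad Move $(y,z)$ by independent $h_a\sim\rho_a$, at a cost of $O(\eps)$. For fixed $(y,z)$, the piece $b_a$ now does not depend on $h_a$. Apply the Cauchy--Schwarz inequality once in each $h_a$ to remove it, and then H\"older's inequality in $(y,z)$. \qed

Now let $Y$ be finite. For $\bh\in H_1\times\cdots\times H_m$ put
\[\Delta_\bh f(y):=\prod_{\omega\in\{0,1\}^m}\C^{|\omega|}f(y+\omega\cdot\bh),\qquad \|f\|_\cH^{2^m}:=\E_\bh\E_y\Delta_\bh f(y).\]
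This defines the usual box seminorm. If $\cK$ has length $m'$, then
\begin{equation}\label{eq:induct}
\|f\|_{\cH,\cK}^{2^{m+m'}}=\E_\bh\|\Delta_\bh f\|_\cK^{2^{m'}}.
\end{equation}
If $f$ is invariant under a subgroup $Q$, then $\|f\|_\cH$ is unchanged on replacing each $H_a$ by $Q+H_a$.

Any \textbf{dual function} $y\mapsto\E_\bh\prod_{\omega\neq 0}f_\omega(y+\omega\cdot\bh)$ with $1$-bounded entries lies in $\A(\cH)$. To see this, let $H_a$ act by subtraction on the coordinate $h_a$, and assign each factor to the first $a$ with $\omega_a=1$. In particular, for $1$-bounded $f$ there is a dual function $\D_\cH f\in\A(\cH)$ with $\E f\,\D_\cH f=\|f\|_\cH^{2^m}$, and it has every translation invariance that $f$ has.

Lemma~\ref{lem:CS} gives $|\E f\Theta|\leq\|f\|_\cH$ for $\Theta\in\A(\cH)$. So if $g_n$ is $1$-bounded and $\Theta_n\in\A(\cH)$ for each $n$, then
\begin{equation}\label{eq:elim}
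\big|\E_n\E_y\,g_n(y)\Theta_n(y)\big|^{2^m}\leq\E_\bh\E_n\E_y\,\Delta_\bh g_n(y).
\end{equation}
We call this step \textbf{eliminating} $\Theta_n$.

Finally, say that $\Theta$ has \textbf{standard form} if $Z=H_1\times\cdots\times H_m$, with $H_a$ acting by addition on its own coordinate. By decomposing $Z$ into orbits, every member of $\A(\cH)$ is a convex combination of functions in standard form.

\subsection{Two estimates for polynomial averages}\label{subs:two}

Here and in Section~\ref{sec:control} we take $0<\delta\leq 1/2$ and $K\geq C\delta^{-C}$. A quantity is \textbf{large} if it is at least $c\delta^C$. All functions are $1$-bounded. All lists of subgroups have bounded length, and are chosen independently of the functions.

Fix a sufficiently big constant $C_1$ and primes $N_j\in[C_1K^j,2C_1K^j]$. Let
\[G_j:=(\bbZ/N_j\bbZ)^2,\qquad G:=G_1\times\cdots\times G_D,\]
\[\Lambda(f_1,\ldots,f_k):=\E_{x\in G}\E_{n\in[K]}\prod_{l=1}^kf_l(x+\nu(n)p_l).\]
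We still write $H_e$ for the image of $H_e$ in $G$. It is a product of lines $\ell_{e,j}\leq G_j$, and genericity gives
\begin{equation}\label{eq:transverse}
H_e+H_{e'}=G\qquad\hbox{whenever}\ e\neq e'.
\end{equation}

\begin{lem}[Two points]\label{lem:two-point}
Let $i\neq l$. If $|\E_x\E_{n\in[K]}f(x)g(x+\nu(n)(p_l-p_i))|\geq\delta$, then $\|f\|_{H_{il},G}$ is large.
\end{lem}

\textbf{Proof}\quad For $\theta\in\prod_j(N_j^{-1}\bbZ/\bbZ)$ let
\[g_\theta(x):=\E_{t\in\prod_j\bbZ/N_j\bbZ}\ g(x+t(p_l-p_i))\cdot\e(-\theta\cdot t).\]
This formula shows that $g_\theta\in\A(H_{il},G)$, with $G$ acting trivially on $t$. The $g_\theta$ are the projections of $g$ onto the eigenspaces of $H_{il}$, so $\sum_\theta|\E fg_\theta|\leq 1$. Our average equals $\sum_\theta(\E fg_\theta)\,\E_n\e(\theta\cdot\nu(n))$.

By Weyl's inequality, $|\E_n\e(\theta\cdot\nu(n))|\geq\delta/2$ forces $\|q\theta_j\|_{\bbR/\bbZ}\leq C\delta^{-C}K^{-j}$ for all $j$ and some $1\leq q\leq C\delta^{-C}$. Since $N_j\ll K^j$, there are $O(\delta^{-O(1)})$ such $\theta$. For one of them $|\E fg_\theta|$ is large. \qed

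The second estimate rests on the main theorem of~\cite{KKL1}. We state it for periodic functions. This form is obtained by applying that theorem to their truncations to very large boxes.

\begin{thm}[Kravitz, Kuca and Leng]\label{thm:KKL}
Let $\mathsf{P}_0,\ldots,\mathsf{P}_m:\bbZ\to\bbZ^{d'}$ be integer polynomials with non-constant pairwise differences. Let $v_l$ and $d_l$ be the leading coefficient and the degree of $\mathsf{P}_l-\mathsf{P}_0$. There are $s$ and $C$, depending only on these polynomials, such that the following holds. If $f_0,\ldots,f_m$ are periodic and $1$-bounded, $K\geq C\delta^{-C}$ and
\[\Big|\E_x\E_{n\in[K]}\prod_{l=0}^mf_l(x+\mathsf{P}_l(n))\Big|\geq\delta,\]
then
\[\E_x\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^{sm}}\C^{|\omega|}f_0\Big(x+\sum_ah_a^{\omega_a}\Big)\geq\delta^C/C.\]
Here the variables $h_a^0,h_a^1$ are independent, and for each $l\geq 1$ there are $s$ indices $a$ for which they are uniform on $\{tv_l:|t|\leq K^{d_l}\}$. \qed
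\end{thm}

A \textbf{flat} is a subgroup $Q=\prod_jQ_j$ of $G$ in which each $Q_j$ is $0$, $G_j$ or one of the lines $\ell_{e,j}$. Sums of flats are flats. An index $i$ is \textbf{free} for $Q$ if $Q$ contains none of the groups $H_{il}$. By~(\ref{eq:transverse}), if $Q\neq G$ then either every index is free, or the exceptions are the two ends of a single edge.

\begin{lem}\label{lem:quotient}
Let $i$ be free for the flat $Q$. Suppose that $f_l$ is $Q$-invariant for every free $l$, and that $|\Lambda(f_1,\ldots,f_k)|\geq\delta$. Then $\|f_i\|_\cK$ is large for some list $\cK$ of flats that strictly contain $Q$.
\end{lem}

\textbf{Proof}\quad Coordinatize $G/Q$ by fixed integer linear forms, using the form $\det(q_{aj}-q_{bj},\,\cdot\,)$ when $Q_j=\ell_{\{a,b\},j}$.

\quad\textbf{Case 1}\quad Suppose that every index is free. Then $\Lambda$ is an average over $G/Q$ along polynomials with non-constant differences. The difference for $\{i,l\}$ has degree $j$, where $j$ is greatest such that $\ell_{\{i,l\},j}\not\leq Q_j$, and its leading coefficient spans the image of that line.

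Apply Theorem~\ref{thm:KKL} with $f_i$ in the r\^ole of $f_0$. The variables $h_a:=h_a^1-h_a^0$ have bounded densities on the corresponding lines, because $N_j\ll K^j$. So $f_i$ has large correlation with a dual function weighted by these densities. The weight does not depend on $x$, and we regard it as one more piece, attached to a copy of $G$ that acts trivially on the $h_a$. Hence $\|f_i\|_\cK$ is large, where $\cK$ consists of $G$ and copies of the flats $Q+\ell_{\{i,l\},j}$ just found.

\quad\textbf{Case 2}\quad Suppose that $H_{ab}\leq Q$. Substitute $x\mapsto x-\nu(n)p_a$. On each coset $x+Q$, Fourier expansion gives
\[\E_{q\in Q}f_a(x+q)f_b(x+q+\nu(n)(p_b-p_a))=\sum_\theta c_x(\theta)\e(\theta\cdot\nu(n)),\qquad\sum_\theta|c_x(\theta)|\leq 1.\]
So we may choose $\theta(x)\in\bbQ^D$ and a unimodular $\gamma(x)$, depending only on $x+Q$, for which
\[\E_x\E_n\,\gamma(x)\e(\theta(x)\cdot\nu(n))\prod_{l\neq a,b}f_l(x+\nu(n)(p_l-p_a))\geq\delta.\]
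Now use the identity $j!\,n^j=\sum_{r=0}^j(-1)^{j-r}\binom{j}{r}(w+rn)^j$. It writes the weight as $\prod_{r=0}^Dg_r(x,w+rn)$, for all $w\in\bbZ$, with periodic unimodular functions $g_r$.

This is an average over $(x,w)$ along polynomials with non-constant differences. Since $i$ is free, each difference involving $f_i$ has a non-constant $G/Q$-component, and that component determines its degree. Since $f_i$ does not depend on $w$, we conclude as in Case 1. \qed

\section{Characteristic norms for polynomials in general position}\label{sec:control}

\subsection{Overview and first results}

We write $G^s$ in a list to mean $s$ copies of $G$.

\begin{thm}[Control by isotropy and nilpotent directions]\label{thm:control}
There is an $s$ such that, if $|\Lambda(f_1,\ldots,f_k)|\geq\delta$, then
\[\|f_i\|_{(H_{il})_{l\neq i},\,G^s}\]
is large for every $i$.
\end{thm}

Theorem~\ref{thm:KKL} detects only leading coefficients, and repeats each direction many times. We first enlarge the directions until they contain the groups $H_{il}$, and then remove the repetitions.

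Say that a list $\cH$ \textbf{controls} position $i$ if $|\Lambda|\geq\delta$ implies that $\|f_i\|_\cH$ is large. Say that $\cH$ is \textbf{available} at position $i$ if $|\Lambda|\geq\delta$ implies that $f_i$ can be replaced by a member of $\A(\cH)$, leaving the other functions unchanged, so that $|\Lambda|$ remains large. The list $(0,G)$ is trivially available.

A list that controls position $i$ is also available there. Indeed, put
\begin{equation}\label{eq:D}
\D(x):=\E_n\prod_{l\neq i}f_l(x+\nu(n)(p_l-p_i)),\qquad\hbox{so that}\quad\Lambda=\E f_i\D.
\end{equation}
Replacing $f_i$ by $\ol{\D}$ makes $\Lambda\geq\delta^2$. So $\|\D\|_\cH$ is large, and $\D_\cH\ol{\D}$ is a suitable replacement.

\begin{lem}[Smoothing]\label{lem:smooth}
Let $\mathcal{T}$ be a set of tuples $(f_l)_{l\neq i}$ that is closed under applying any $\Delta_\bh$ to all entries. Suppose that $\cK$ controls position $i$ whenever $f_i$ is $Q$-invariant and $(f_l)_{l\neq i}\in\mathcal{T}$.

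If $f_i\in\A(Q,\cG)$, $(f_l)_{l\neq i}\in\mathcal{T}$ and $|\Lambda|\geq\delta$, then $f_i$ can be replaced by a member of $\A(\cK,\cG)$ so that $|\Lambda|$ remains large.
\end{lem}

\textbf{Proof}\quad We may assume that $f_i$ has standard form. Let $Y:=G\times Q\times Z$, where $Z$ is the product of the groups in $\cG$. Then
\[f_i(x)=\E_{q,z}\,b(x,q,z)\,c(x,q,z).\]
Here $b$ is invariant under $\tilde Q:=\{(u,u,0):u\in Q\}$. The function $c$ is a product of pieces, one for each $H\in\cG$, invariant under the graph $\tilde H:=\{(h,0,h):h\in H\}$. Let $\tilde\cG$ be the list of these graphs.

With $\D$ as in~(\ref{eq:D}), let $b^*$ be the average of $\ol{c\D}$ over cosets of $\tilde Q$. Then $\E_Y\,b^*c\D=\|b^*\|_2^2\geq\delta^2$. Expand $\D$ and eliminate $c$. This shows that the average over $\tilde\bh$ and $z$ of $\Lambda$ is large, when $\Lambda$ is evaluated at the functions $\Delta_\bh f_l$, $l\neq i$, and
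\[u_{\bh,z}(x):=\E_{q\in Q}\,\Delta_{\tilde\bh}b^*(x,q,z).\]
Here $\tilde\bh$ ranges over the groups in $\tilde\cG$ and $\bh$ is its projection to $G$.

The function $u_{\bh,z}$ is $Q$-invariant, because $b^*$ is $\tilde Q$-invariant. By hypothesis $\E\|u_{\bh,z}\|_\cK$ is large. The triangle inequality and~(\ref{eq:induct}) now show that $\|b^*\|_{\tilde\cG,\cK}$ is large, where $\cK$ acts on the first coordinate of $Y$.

Let $\Theta:=\D_{\tilde\cG,\cK}\ol{b^*}$. It is $\tilde Q$-invariant, so $\E_Y\,\Theta c\D=\E_Y\,\Theta\ol{b^*}$ is large. Also $\Theta c\in\A(\tilde\cG,\cK)$. Adjoining $(q,z)$ to the auxiliary space shows that $\E_{q,z}\Theta c\in\A(\cG,\cK)$, and this is the replacement. \qed

\subsection{Enlarging the flats}

\begin{prop}\label{prop:enlarge}
Let $Q$ be a flat, let $I$ be a set of indices that are free for $Q$, and let $i\in I$. There is a list of flats strictly containing $Q$ that controls position $i$ for all tuples in which $f_l$ is $Q$-invariant for every $l\in I$.
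\end{prop}

\textbf{Proof}\quad We use upward induction on $Q$ and, for fixed $Q$, downward induction on $I$. If $I$ contains every free index, this is Lemma~\ref{lem:quotient}.

Otherwise let $l\notin I$ be free for $Q$. We claim that $f_l$ can be replaced by a member of $\A(\cH_l)$, where no flat in $\cH_l$ is contained in $Q$. Start from the list $(0,G)$. While the list has a member $Q'\leq Q$, use Lemma~\ref{lem:smooth} to exchange $Q'$ for flats that strictly contain it. The control required by that lemma is the proposition for $(Q',\{l\})$ if $Q'\neq Q$, and for $(Q,I\cup\{l\})$ if $Q'=Q$. Both are known by induction, and $\Delta_\bh$ preserves invariance. The process stops because chains of flats have bounded length.

Make this replacement for every free $l\notin I$, and eliminate all the new functions. What remains is an average of values of $\Lambda$ in which those positions carry the function $1$, and each other position carries $\Delta_\bh f_l$. Lemma~\ref{lem:quotient} applies to these tuples. By~(\ref{eq:induct}), $\|f_i\|_{(\cH_l)_l,\cK}$ is large, with $\cK$ as in that lemma. Since $f_i$ is $Q$-invariant we may add $Q$ to every member of every $\cH_l$, and all the resulting flats strictly contain $Q$. \qed

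Taking $I=\{i\}$ and applying Lemma~\ref{lem:smooth} repeatedly gives the following.

\begin{cor}\label{cor:enlarge}
Suppose that a list of flats $(Q,\cG)$ is available at position $i$. Then so is some list $(\cK,\cG)$ in which every member of $\cK$ is a flat containing $Q$ and one of the groups $H_{il}$. \qed
\end{cor}

\subsection{One copy of each edge}

\begin{prop}\label{prop:one-copy}
For some $s$, the list $((H_{il})_{l\neq i},G^s)$ is available at position $i$ for every $i$.
\end{prop}

\textbf{Proof}\quad Apply Corollary~\ref{cor:enlarge} to $(0,G)$ and shrink the resulting flats. This gives, for each $i$, an available list $\cH_i$ consisting of copies of $G$ and of the groups $H_{il}$. Call an edge $\{i,l\}$ \textbf{settled} if $H_{il}$ occurs at most once in each of $\cH_i$ and $\cH_l$. It suffices to show how to settle a given edge $\{a,b\}$ without unsettling any other.

Replace $f_l$ by a member of $\A(\cH_l)$ for each $l\neq a,b$, and eliminate these functions. Lemma~\ref{lem:two-point} and~(\ref{eq:induct}) show that the list
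\[\big(H_{ab},\ G,\ (\cH_l)_{l\neq a,b}\big)\]
controls position $a$, so it is available there. It contains $H_{ab}$ once. For $l\neq a,b$, it contains $H_{al}$ as often as $\cH_l$ does.

Its other members are $G$ and groups $H_e$ with $a\notin e$. By Corollary~\ref{cor:enlarge} and~(\ref{eq:transverse}), each such $H_e$ can be exchanged for copies of $G$. Take the resulting list as the new $\cH_a$, and do the same for $b$. \qed

\subsection{Completion of the proof}

\textbf{Proof of Theorem~\ref{thm:control}}\quad Fix $i$. Use Proposition~\ref{prop:one-copy} to replace each $f_l$, $l\neq i$, by a function in standard form. Let $Z_l$ be its auxiliary group and $b_{lm}$ its piece for $H_{lm}$. Put $Y:=G\times\prod_{l\neq i}Z_l$, with projection $\pi:Y\to G$.

For an edge $e=\{l,m\}$ not containing $i$, we merge two pieces into
\[B_e(x,z):=b_{lm}(x,z_l)\,b_{ml}(x,z_m).\]
This is invariant under a subgroup $W_e\leq Y$ with $\pi(W_e)=H_e$. Moreover,
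\[b_{lm}(x+\nu(n)p_l,z_l)\,b_{ml}(x+\nu(n)p_m,z_m)=B_e\big((x,z)+y_e(n)\big),\]
where $y_e(n)$ has $G$-coordinate $\nu(n)p_l$, has $\nu(n)(p_l-p_m)$ in the $H_e$-coordinate of $Z_m$, and is zero elsewhere. So we have a large average of the form
\begin{equation}\label{eq:lifted}
\E_{y\in Y}\E_n\,f_i(\pi y+\nu(n)p_i)\prod_aB_a(y+y_a(n)),\qquad B_a\in\A(\mathcal{W}_a).
\end{equation}
Among all the subgroups in the lists $\mathcal{W}_a$, exactly one projects onto each $H_e$, and the rest project onto $G$.

We now remove the edges $e=\{l,m\}$ that do not contain $i$, one at a time. Write~(\ref{eq:lifted}) as $\E_YB_e\D'$, and let $B^*$ be the average of $\ol{\D'}$ over cosets of $W_e$. Then~(\ref{eq:lifted}) is still large with $B^*$ in place of $B_e$. Eliminating all the other $B_a$ leaves the large average
\[\E_\bh\E_y\E_n\,\Delta_\bh B^*(y)\,\Delta_{\pi\bh}f_i(\pi y+\nu(n)(p_i-p_l)).\]
Apply Lemma~\ref{lem:two-point} for each $\bh$ and $z$. It follows that $\|B^*\|_{\mathcal{W}}$ is large, where $\mathcal{W}$ consists of $H_{il}\times 0$, $G\times 0$ and the lists of the other $B_a$.

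Since $B^*$ is $W_e$-invariant, we may add $W_e$ to each member of $\mathcal{W}$. By~(\ref{eq:transverse}) they then all project onto $G$. Replacing $B_e$ by $\D_{\mathcal{W}}\ol{B^*}$ keeps~(\ref{eq:lifted}) large and removes $H_e$ from the list of projections.

Once every such edge has been removed, eliminate all the $B_a$. The result is a box norm of $f_i\circ\pi$, and it equals a norm of $f_i$ of the required form. \qed

\section{Refinements and hereditary regularity}\label{sec:refine}

\subsection{States and refinements}

We return to the integers. For $x\in R^k$ let
\[y_i(x):=\sum_{l}x_l(p_l-p_i)\in V.\]
This does not depend on $x_i$. On the subgroup
\[\Sigma:=\{a\in R^k:a_1+\cdots+a_k=0\}\]
all the maps $y_i$ agree. Their common restriction $y:\Sigma\to V$ is onto. If $\be_1,\ldots,\be_k$ is the standard basis of $R^k$, then
\begin{equation}\label{eq:simplex}
y_i(a-t\be_1)=y(a)+tp_i\qquad(a\in\Sigma,\ t\in R).
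\end{equation}
We identify $\Sigma$ with $R^{k-1}$ by dropping the last coordinate. In any of the lattices $R^n$, we write $B_L$ for the box $[L]^{Dn}$.

\begin{dfn}[Subdivisions]
A \textbf{subdivision} of $B_L\subset R^n$, of size $L'\leq L$, is a random pair $(b,r)\in R^n\times\bbN$, taking finitely many values, with the following property. If $a$ is independent of $(b,r)$ and uniform on $B_{L'}$, then the law of $b+\nu(r)a$ is within $1/L'-1/L$ of the uniform law on $B_L$ in total variation.
\end{dfn}

Subdivisions can be composed, since the errors telescope. If $L\geq C$ and $L'\leq L^{1/3}$, we may take $r=1$ and let $b$ be uniform on $B_L$, possibly with an independent perturbation of size $O(L^{1/2})$. We call these subdivisions \textbf{trivial}.

\begin{dfn}[States and refinements]
A \textbf{state} of size $L$ is a finite probability space, whose points we call \textbf{cells}, together with the integer $L$. A function on the state assigns a function $\phi:R^k\to\bbR$ to each cell. With $K:=\lfloor L^{1/(2D)}\rfloor$, we put
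\[\E^*\phi:=\E_{\mathrm{cells}}\E_{a\in B_L\subset\Sigma}\,\phi(a),\qquad \E^\nu\phi:=\E_{\mathrm{cells}}\E_{a\in B_L\subset\Sigma}\E_{n\in[K]}\,\phi(a-\nu(n)\be_1).\]
A \textbf{refinement} of size $L'$ is obtained by choosing a subdivision of size $L'$ for each cell, possibly with further random data. The new cells record these choices. Functions are carried along by $\phi\mapsto\phi(b+\nu(r)\,\cdot\,)$, and keep their names.
\end{dfn}

A refinement changes $\E^*\phi$ by $O(\|\phi\|_\infty/L')$, but it may change $\E^\nu\phi$ completely. It turns $f\circ y_i$ into $f'\circ y_i$, where $f'=f(y(b)+\nu(r)\,\cdot\,)$ is the same for every $i$.

\subsection{A local inverse lemma}

The next lemma says that directions which fill the whole space can be discarded after a subdivision. Its constants may depend on the subgroups in it, which will always come from a fixed finite collection.

\begin{lem}\label{lem:local}
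Let $S\subset[k]$ be non-empty, let $o\in[k]\setminus S$, and put $w_l:=\be_l-\be_o$. Let $u:\Sigma\to[-1,1]$ be invariant under a subgroup $W_0$. Let $W_1,\ldots,W_s$ be subgroups such that each $W_\beta+W_0$ has finite index in $\Sigma$. Suppose that $L\geq\exp_4(C/\delta)$ and that
\[|\E_{B_L}u\Theta|\geq\delta\qquad\hbox{for some}\ \Theta\in\A((Rw_l)_{l\in S},W_1,\ldots,W_s).\]
Put $\eta_1:=\exp(-C/\delta)$. Then there are a subdivision $(b,r)$, of a size $L'\geq L^{\eta_1}$ depending only on $L$ and $\delta$, and random points $c_\omega\in\Sigma$ for $\omega\subseteq S$ with $c_\emptyset=b$, such that
\begin{equation}\label{eq:local}
\E\Big|\E_{a\in B_{L'}}\E_{h\in B_{L'}\subset R^S}\prod_{\omega\subseteq S}u\Big(c_\omega+\nu(r)\Big(a+\sum_{l\in\omega}h_lw_l\Big)\Big)\Big|\geq\eta_1.
\end{equation}
\end{lem}

\textbf{Proof}\quad We may assume $s\geq 2$. Put $L_1:=\lfloor L^{1/2}\rfloor$ and $L_2:=\lfloor L^{1/4}\rfloor$, write $\omega\cdot h:=\sum_{l\in\omega}h_lw_l$, and let
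\[U(a,h):=\prod_{\omega\subseteq S}u(a+\omega\cdot h),\qquad(a,h)\in Y_0:=\Sigma\times R^S.\]
As before, `large' means at least $c\delta^C$.

\quad\textbf{Step 1}\quad Choose an integer $q\geq 1$ and homomorphisms $\kappa_\beta:\Sigma\to W_\beta$ with $\kappa_\beta(g)-qg\in W_0$. Apply Lemma~\ref{lem:CS}, using the images of boxes of side $L_1$ under the maps $h\mapsto hw_l$ and $\kappa_\beta$. Absorb the variables with superscript $0$ into $a$, and then fix them. We find that
\[\E_{a,h,g}\,U(a,h)\prod_{\emptyset\neq\tau\subseteq[s]}\ \prod_{\omega\subseteq S}u\Big(a+\omega\cdot h+q\sum_{\beta\in\tau}g_\beta\Big)\]
is large. Here $a$ is uniform on $B_L$, while $h\in R^S$ and $g\in\Sigma^s$ are uniform on boxes of side $L_1$.

\quad\textbf{Step 2}\quad Consider the factor indexed by $(\tau,\omega)$, and pick $\beta\in\tau$. For every $(a',h')\in Y_0$, this factor is invariant under
\[(a,h,g_\beta)\mapsto(a+qa',\ h+qh',\ g_\beta-a'-\omega\cdot h').\]
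Let $s'\geq 2$ be the number of these factors. Apply Lemma~\ref{lem:CS} again, on $Y_0\times\Sigma^s$ and with boxes of side $L_2$. Writing $\xi=(a,h)$, we find that
\[\E_\xi\,\E_{\xi^0_j,\xi^1_j\in B_{L_2}}\prod_{\epsilon\in\{0,1\}^{s'}}U\Big(\xi+q\sum_j\xi_j^{\epsilon_j}\Big)\]
is large.

\quad\textbf{Step 3}\quad Replace $\xi$ by $\xi+\xi'$, with $\xi'$ uniform on $B_{L_2}$. For fixed $\xi$, all arguments now lie in $\xi+B_{L_3}$, where $L_3:=(1+qs')L_2$. Let $U_\xi$ be the restriction of $U(\xi+\,\cdot\,)$ to $B_{L_3}$, extended by zero, and let $n$ be the rank of $Y_0$.

The average over the $\xi_j^0,\xi_j^1$ is non-negative for every function and base point. So we may extend the sum over $\xi'$ to all of $Y_0$, using $U_\xi$. This bounds the contribution of $\xi$ by
\[L_2^{-n}\sum_{\xi'\in Y_0}\ \sum_{\bh\in Y_0^{s'}}\mu(h_1)\cdots\mu(h_{s'})\,\Delta_\bh U_\xi(\xi'),\]
where $\mu\leq L_2^{-n}$ is the law of $q(\xi^1_j-\xi^0_j)$.

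The sum over $\xi'$ and any one $h_j$ is non-negative, with or without the weight $\mu(h_j)$. Using this first for $h_1$ and then for $h_2$, we may replace every weight by $L_2^{-n}$. Hence $L_3^{-n(s'+1)}\sum_{\xi',\bh}\Delta_\bh U_\xi(\xi')$ is large for a large proportion of $\xi$.

For those $\xi$ subdivide $B_{L_3}$ using Proposition~\ref{prop:tiling}, and for the others subdivide trivially. The $\Sigma$-component of $\xi$ defines a trivial subdivision of $B_L$ of size $L_3$. Composing it with the projection to $\Sigma$ of these subdivisions gives~(\ref{eq:local}). \qed

\subsection{Monomials}

Let $\A_i$ be the set of real-valued functions on $V$ that lie in $\A((H_{il})_{l\neq i})$.

\begin{dfn}[Monomials]
Let $\cS$ be a non-empty family of subsets of $[k]$ that is closed under taking subsets. An \textbf{$\cS$-monomial} is a function on $R^k$ of the form
\[\prod_{S\in\cS}\ \prod_{i\notin S}F_{i,S}\Big(\sum_{l\in S}x_l(p_l-p_i)\Big),\qquad F_{i,S}\in\A_i.\]
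We write $2^S$ for the family of all subsets of $S$, and $\partial S$ for the family of its proper subsets. We let $\cP_i$ be the set of functions of the form $F\circ y_i$ that are finite convex combinations of $\partial([k]\setminus\{i\})$-monomials.
\end{dfn}

The $\cS$-monomials include the constants in $[-1,1]$. They are closed under products and under the substitutions $x\mapsto c+\nu(r)x$, $c\in R^k$. The same holds for $\cP_i$. Fixing any of the coordinates in $S$ turns a $2^S$-monomial into a $\partial S$-monomial.

On $\Sigma$, arbitrary functions of different sets of coordinates can be strongly related: for instance, $a_1+a_2=-a_3-a_4$ when $k=4$. The next lemma shows that, for monomials, genericity rules out the relations that would harm us.

\begin{lem}\label{lem:monomial}
Let $1\leq|S|\leq k-2$, let $o\notin S$, and put $w_l:=\be_l-\be_o$ and
\[W_0:=\{a\in\Sigma:a_l=0\ \hbox{for all}\ l\in S\},\qquad\cS(S):=\{S'\neq S:|S'|\leq|S|\}.\]
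There are subgroups $W_1,\ldots,W_s$, with each $W_\beta+W_0$ of finite index in $\Sigma$, such that every $\cS(S)$-monomial restricts on $\Sigma$ to a member of $\A((Rw_l)_{l\in S},W_1,\ldots,W_s)$.
\end{lem}

\textbf{Proof}\quad Since such a class is closed under products, it suffices to treat one factor $F\circ\phi$. Here $F\in\A_i$ and $\phi(a)=\sum_{m\in S'}a_m(p_m-p_i)$, with $S'\in\cS(S)$ and $i\notin S'$. Choose $l_0\in S\setminus S'$.

If $S'\subset S$, the factor is invariant under $Rw_{l_0}$ and we are done. Otherwise it lies in $\A((\phi^{-1}H_{il})_{l\neq i})$, and we examine each $l$ in turn.

Suppose first that $S'\setminus S=\{l\}$, which happens for at most one $l$. Then $\phi(w_{l_0})$ is $p_i-p_l$ if $o=l$, and is $0$ otherwise. So $\phi^{-1}H_{il}$ can be shrunk to $Rw_{l_0}$.

For any other $l$ there is an $m\in S'\setminus S$ with $m\neq l$. Choose $m'\notin S\cup\{m\}$, so that $R(\be_m-\be_{m'})\leq W_0$. Then $\phi(\be_m-\be_{m'})$ is $p_m-p_{m'}$ or $p_m-p_i$. Since $m\notin\{i,l\}$, each of its $D$ components is linearly independent of the corresponding component of $p_l-p_i$. Hence $\phi(W_0)+H_{il}$ has finite index in $V$, and so $W_0+\phi^{-1}H_{il}$ has finite index in $\Sigma$. We take these groups $\phi^{-1}H_{il}$, for all such $(i,S',l)$, as the $W_\beta$. \qed

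\subsection{Two inverse statements}

\begin{prop}\label{prop:inverse}
Put $\eta(\delta):=1/\exp_2(C/\delta)$, and consider a state of size $L\geq\exp_6(C/\delta)$.

\quad\textbf{(1)}\quad Suppose that each cell carries functions $f_1,\ldots,f_k:V\to[-1,1]$, and that $|\E^\nu\prod_lf_l\circ y_l|\geq\delta$. Then for each $i$ there are a refinement of size at least $L^{\eta(\delta)}$ and a function $T$ on it, lying in $\cP_i$ in every cell, such that
\[\E^*(f_i\circ y_i)T\geq\eta(\delta).\]

\quad\textbf{(2)}\quad Let $1\leq|S|\leq k-2$. Suppose that, in each cell, $u$ is a $1$-bounded sum of at most $M$ $2^S$-monomials and $\Theta$ is an $\cS(S)$-monomial. Suppose also that $|\E^*u\Theta|\geq\delta$ or $|\E^\nu u\Theta|\geq\delta$. Then there are a refinement of size at least $L^{\eta(\delta)}$ and a $1$-bounded function $T$ on it, a sum of at most $M^{2^k}$ $\partial S$-monomials in every cell, such that
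\[\E^*uT\geq\eta(\delta).\]
\end{prop}

\textbf{Remark}\quad It is essential that $\eta(\delta)$ in part (2) does not depend on $M$. \fin

\textbf{Proof}\quad It suffices to treat a single cell. Indeed, the hypothesis holds with $\delta/2$ in a proportion at least $\delta/2$ of the cells, and in the others we subdivide trivially and take $T=0$. The same remark applies after each intermediate subdivision.

\quad\textbf{(1)}\quad Let $B:=\prod_j[K^j]^2\subset V$, and fix a homomorphism $\sigma:V\to\Sigma$ that is a right inverse to $y$. We use~(\ref{eq:simplex}) and translate $a$ by $\sigma(v-\nu(n)p_i)$, which has size $O(L^{1/2})$ for $v\in B$. This gives
\[\E_{a\in B_L}\Big|\E_{v\in B}\E_{n\in[K]}\prod_lf_l\big(y(a)+v+\nu(n)(p_l-p_i)\big)\Big|\geq\delta/2.\]
For fixed $a$, restrict $f_i(y(a)+\,\cdot\,)$ to $B$, and restrict the other functions to a bounded dilate of this box. If $C_1$ is big enough, the inner average becomes a bounded multiple of $\Lambda$ on the group $G$ of Subsection~\ref{subs:two}. Theorem~\ref{thm:control} provides dual functions $\Theta_a\in\A((H_{il})_{l\neq i},V^s)$ such that
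\[\E_a\E_{v\in B}\,f_i(y(a)+v)\Theta_a(v)\geq c\delta^C.\]

Replace $v$ by $v+y(a')$, where $a'$ is uniform on a box of side $\lfloor K^{1/2}\rfloor$. This changes the average by $O(K^{-1/2})$. So on the trivial subdivision with $b=a+\sigma(v)$, the function $f_i\circ y$ has large average correlation with members of $\A((Rw_l)_{l\neq i},\Sigma^s)$, where $w_l=\be_l-\be_i$. Apply Lemma~\ref{lem:local} with $S=[k]\setminus\{i\}$ and $W_0=0$.

Now consider a resulting cell in which the absolute value in~(\ref{eq:local}) is at least $\eta_1/2$, where now $\eta_1=\exp(-C\delta^{-C})$. That expression has the form
\[\E_{a,h\in B_{L'}}\prod_{\omega\subseteq S}u_\omega\Big(y(a)+\sum_{l\in\omega}h_l(p_l-p_i)\Big),\]
where $u_\emptyset$ is the refined $f_i$. Choose a prime $N'\in[CL',2CL']$, and make each $u_\omega$ periodic modulo $N'$ without changing it at the points that occur.

On $V/N'V$ the law of $y(a)$ has a density $\rho\leq C$. Each $h_l(p_l-p_i)$ has a bounded density on the image of $H_{il}$. As $|S|\geq 2$, that density can be absorbed into the piece of another index. Therefore $\|\rho u_\emptyset\|_{(H_{il})_{l\neq i}}\gg\eta_1$.

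Expand this norm as an average over cubes, with $\rho u_\emptyset/C$ at every vertex. For each vertex $\omega\neq\emptyset$ in turn, replace its entry by the dual function $F_\omega$ of the other entries. Each replacement at worst squares the average, and each $F_\omega$ lies in $\A_i$. So the function
\[F(v):=\E_{h\in(R/N'R)^S}\prod_{\omega\neq\emptyset}F_\omega\Big(v+\sum_{l\in\omega}h_l(p_l-p_i)\Big)\]
satisfies $\E_{a\in B_{L'}}(u_\emptyset F)(y(a))\gg\eta_1^{O(1)}$. Substituting $h_l=z_l-x_l$ writes $F\circ y_i$ as an average over $z$ of $\partial S$-monomials. We take $T:=F\circ y_i$.

\quad\textbf{(2)}\quad There is a $t\in\{0\}\cup\nu([K])$ with $|\E_{a\in B_L}(u\Theta)(a-t\be_1)|\geq\delta$. Pick $o\notin S$ and translate $a$ by $t(\be_1-\be_o)$. Since $u$ does not depend on $x_o$, we get
\[|\E_{a\in B_L}\,u(a)\Theta(a-t\be_o)|\geq\delta/2.\]
The second factor is again an $\cS(S)$-monomial, so Lemmas~\ref{lem:monomial} and~\ref{lem:local} give~(\ref{eq:local}).

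Subdivide trivially once more, to size $\lfloor L'^{1/3}\rfloor$, and call the new variable $a'$. Substituting $h_l\mapsto h_l-a'_l$ costs $O(L'^{-2/3})$. The factor indexed by $\omega$ is then obtained from a translate and dilate of $u$ by fixing the coordinates in $\omega$. In each new cell choose the best $h$ and the best sign, and let $T$ be that sign times the product of the factors with $\omega\neq\emptyset$. Each such factor is a $1$-bounded sum of at most $M$ $\partial S$-monomials. \qed

\subsection{A hereditary regularity lemma}

By an \textbf{algebra} we mean an increasing sequence $\B(M)$, $M\in\bbN$, of sets of real functions on $R^k$ with the following properties. Each $\B(M)$ is preserved by refinement, $\B(1)$ contains the constants in $[-1,1]$, and
\[\B(M)+\B(M')\subseteq\B(M+M'),\qquad\B(M)\cdot\B(M')\subseteq\B(MM').\]
Our two examples are $\B(M)=M\cP_i$, and the sums of at most $M$ $\partial S$-monomials.

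\begin{lem}\label{lem:reg}
Let $\phi_1,\ldots,\phi_J$ be $[0,1]$-valued functions on a state of size $L$, and let $\B_1,\ldots,\B_J$ be algebras. Let $0<\eps<1$ and $\kappa\geq 1$, put $\rho:=\lceil 6J/\eps^2\rceil$, and suppose that $L^{\kappa^{-\rho}}\geq 16\rho/\eps^2$.

Then there are a refinement of size $L'\geq L^{\kappa^{-\rho}}$, an integer $M\leq\exp_2(C\rho)$, and $(0,1)$-valued functions $g_j$, lying in $\B_j(M)$ in every cell, such that
\begin{enumerate}
\item $\sum_j\E^*\phi_j\log(1/g_j)\leq J$;
\item on every further refinement of size at least $L'^{1/\kappa}$, we have $\E^*(\phi_j-g_j)T\leq\eps$ for every $j$ and every $1$-bounded $T$ that lies in $\B_j((M+2)^{2^k})$ in each cell.
\end{enumerate}
\end{lem}

\textbf{Remark}\quad Neither $\rho$ nor the bound on $M$ depends on the \textbf{budget} $\kappa$. \fin

\textbf{Proof}\quad Start with $g_j=1/2$ and $M=1$. Consider the non-negative potential
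\[\sum_j\E^*\Big(\phi_j\log\frac{1}{g_j}+(1-\phi_j)\log\frac{1}{1-g_j}\Big),\]
whose initial value is $J\log 2$. If the second conclusion fails, pass to a refinement that witnesses the failure. Then replace the offending $g=g_j$ by
\[g':=g+\tfrac{\eps}{2}Tg(1-g),\]
and replace $M$ by $(M+2)^{2^k+2}$. We have
\[g'=g\big(1+\tfrac{\eps}{2}T(1-g)\big),\qquad 1-g'=(1-g)\big(1-\tfrac{\eps}{2}Tg\big).\]
So $g'$ is $(0,1)$-valued. Since $\log(1+x)\geq x-x^2$ for $|x|\leq 1/2$, the update lowers the potential by at least
\[\tfrac{\eps}{2}\,\E^*(\phi_j-g)T-\eps^2/4\geq\eps^2/4.\]

During the first $\rho$ steps the integrand of the potential is at most $J+\rho\leq 2\rho$. So each refinement raises the potential by at most $\eps^2/8$, and each full step lowers it by at least $\eps^2/8$. As $\rho\eps^2/8>J\log 2$, the process stops in fewer than $\rho$ steps. The first conclusion holds because the potential has not increased. \qed

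\section{Proof of the density bound}\label{sec:proof}

Let $A\subseteq[N]^d$ have density $\alpha$. Call a quantity \textbf{tame} if it is at most $\exp_m(C/\alpha)$ for some $m$ depending only on $k$. We must show that $A$ contains the configuration once $N$ exceeds a suitable tame quantity.

List the non-empty subsets of $[k]$ with at most $k-2$ elements as $S_1,\ldots,S_\tau$, in order of non-increasing size. Put
\[\beta:=\frac{\alpha}{2}\exp(-2k/\alpha),\qquad\eps:=\frac{\beta}{4(k+2\tau+2)}.\]
We will apply Lemma~\ref{lem:reg} in stages $0,1,\ldots,\tau$, with budgets $\kappa_0,\ldots,\kappa_\tau$ to be chosen afterwards. We write $o(1)$ for errors bounded by a tame multiple of $L^{-c}$, where $L$ is the size of the last state.

\subsection{The approximations}

The initial state has size $\lfloor N^{1/2}\rfloor$. Its cells are the points $x_0\in[N]^d$, with equal weights, and they carry the function
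\[f(v):=1_A(x_0+\Pi v),\qquad v\in V.\]
Thus $\E^*f\circ y_i=\alpha+O(N^{-1/2})$.

\quad\textbf{Stage 0}\quad Apply Lemma~\ref{lem:reg} to the $k$ functions $f\circ y_i$, with the algebras $M\cP_i$, accuracy $\eta(\eps)/2$ and budget $\kappa_0$. This gives $(0,1)$-valued functions $g_i\in M_0\cP_i$, where $M_0$ is the tame upper bound from the lemma.

On $\Sigma$ the functions $f\circ y_i$ coincide, and their mean $\bar\alpha$ is at least $\alpha/2$. Apply Jensen's inequality with the weight $f\circ y/\bar\alpha$, and use the first conclusion of the lemma. This gives
\begin{equation}\label{eq:jensen}
\E^*\prod_ig_i\ \geq\ \bar\alpha\exp(-k/\bar\alpha)\ \geq\ \beta.
\end{equation}

In each cell, $g_i$ is $M_0$ times an average of monomials. Sampling $J_0:=\lceil(kM_0^k/\eps)^2\rceil$ of them independently gives a function $\tilde g_i$ with
\[|\tilde g_i|\leq M_0,\qquad\E^*|g_i-\tilde g_i|\leq M_0J_0^{-1/2}.\]
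It is a sum of $J_0$ monomials, and like $g_i$ it does not depend on $x_i$. So $|g_i-\tilde g_i|$ takes the same value at $a-\nu(n)\be_1$ as at the point $a+\nu(n)(\be_i-\be_1)$ of $\Sigma$. It follows that $\E^\nu|g_i-\tilde g_i|=\E^*|g_i-\tilde g_i|+o(1)$ in every later state. Setting $\Phi_0:=\prod_i\tilde g_i$ and telescoping, we have
\begin{equation}\label{eq:sample}
\E^*\Big|\prod_ig_i-\Phi_0\Big|\leq\eps+o(1),\qquad\E^\nu\Big|\prod_ig_i-\Phi_0\Big|\leq\eps+o(1)
\end{equation}
in every later state.

\quad\textbf{Stage $\sigma$, for $1\leq\sigma\leq\tau$}\quad Let $\cS_\sigma:=\{S_\sigma,\ldots,S_\tau,\emptyset\}$. Suppose that $\Phi_{\sigma-1}$ is a sum of $J_\sigma$ $\cS_\sigma$-monomials in each cell. This holds for $\sigma=1$ with $J_1:=J_0^k$. Write
\[\Phi_{\sigma-1}=\sum_{j\leq J_\sigma}\psi_j\Theta_j,\]
where $\psi_j$ collects the factors indexed by $S_\sigma$, so that $\Theta_j$ is an $\cS(S_\sigma)$-monomial.

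Put $\delta_\sigma:=\eps/(2J_\sigma)$. Apply Lemma~\ref{lem:reg} to the functions $\phi_j:=(1+\psi_j)/2$, with the algebra of sums of $\partial S_\sigma$-monomials, accuracy $\eta(\delta_\sigma)/2$ and budget $\kappa_\sigma$. Call the resulting functions $g_{\sigma,j}$, and put
\[\Phi_\sigma:=\sum_j(2g_{\sigma,j}-1)\Theta_j.\]
This is a sum of $J_{\sigma+1}$ $\cS_{\sigma+1}$-monomials. We may pad with zero terms, so that $J_{\sigma+1}$ depends only on $J_\sigma$ and $\eps$.

The last function $\Phi_\tau$ is constant in each cell.

\subsection{Choice of the budgets}

Let $\rho_\sigma$ be the value of $\rho$ at stage $\sigma$, and put $\delta_0:=\eps$. The numbers $J_\sigma$, $\delta_\sigma$ and $\rho_\sigma$ do not depend on any of the budgets. Each stage adds an absolutely bounded number of exponentials, and $\tau\leq 2^k$. So $J_\sigma$, $\rho_\sigma$ and $1/\eta(\delta_\sigma)$ are all tame.

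Now define, by downward recursion,
\[\kappa_\sigma:=\eta(\delta_\sigma)^{-1}\prod_{\sigma'>\sigma}\kappa_{\sigma'}^{\rho_{\sigma'}}.\]
These are tame as well. The last state therefore has size $L\geq N^{1/\kappa}$ for some tame $\kappa$. If $N$ exceeds a suitable tame quantity, then all the size conditions in Proposition~\ref{prop:inverse} and Lemma~\ref{lem:reg} hold, and the errors $o(1)$ add up to less than $\beta/4$.

The budgets were chosen to have the following property. Any refinement of the last state of size at least $L^{\eta(\delta_\sigma)}$ is covered by the second conclusion of Lemma~\ref{lem:reg} at stage $\sigma$.

\subsection{Completion of the proof}

\textbf{Proof of Theorem~\ref{thm:main}}\quad We work in the last state. First,
\begin{equation}\label{eq:top}
\Big|\E^\nu\prod_if\circ y_i-\E^\nu\prod_ig_i\Big|\leq k\eps.
\end{equation}
To see this, change the factors one at a time. Each $g_i$ is a function of $y_i$, so Proposition~\ref{prop:inverse}(1) applies to each difference. A difference greater than $\eps$ would give a refinement and a $T\in\cP_i$ with $\E^*(f\circ y_i-g_i)T\geq\eta(\eps)$, contrary to stage $0$.

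Next, let $\sigma\geq 1$, and let $M$ be the integer produced at stage $\sigma$. We have
\[\Phi_{\sigma-1}-\Phi_\sigma=2\sum_j(\phi_j-g_{\sigma,j})\Theta_j,\]
and each $\phi_j-g_{\sigma,j}$ is a $1$-bounded sum of at most $M+2$ $2^{S_\sigma}$-monomials. By Proposition~\ref{prop:inverse}(2) and stage $\sigma$, each product $(\phi_j-g_{\sigma,j})\Theta_j$ has both of its averages at most $\delta_\sigma$ in modulus. Hence
\begin{equation}\label{eq:lower}
|\E^\nu(\Phi_{\sigma-1}-\Phi_\sigma)|\leq\eps,\qquad|\E^*(\Phi_{\sigma-1}-\Phi_\sigma)|\leq\eps.
\end{equation}

Since $\Phi_\tau$ is constant in each cell, $\E^\nu\Phi_\tau=\E^*\Phi_\tau$. Combining this with (\ref{eq:jensen})--(\ref{eq:lower}) gives
\[\E^\nu\prod_if\circ y_i\ \geq\ \E^*\prod_ig_i-(k+2\tau+2)\eps-o(1)\ \geq\ \beta/2.\]

In each cell of the last state, $f(v)=1_A(x_1+\Pi(\nu(r)v))$ for some $x_1\in\bbZ^d$ and $r\geq 1$. So by~(\ref{eq:Pi}) and~(\ref{eq:simplex}) there are $x\in\bbZ^d$ and $r\geq 1$ such that
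\[x+P_i(rn)-P_1(rn)\in A\qquad\hbox{for all}\ i\]
holds for at least $\beta K/2$ values of $n\in[K]$. Two of these points coincide for at most $Dk^2$ values of $n$, and $\beta K/2>Dk^2$ when $N$ exceeds a tame quantity. This completes the proof. \qed

\section{Closing remarks}

We have made no attempt to optimize the number of logarithms. The proof gives $m=O(2^k)$.

Theorem~\ref{thm:main} does not cover every polynomial configuration. Its hypothesis excludes squares, three-dimensional corners and $x,\ x+n,\ x+2n,\ x+n^2$, for example.

General position enters in two places. In Section~\ref{sec:control} it ensures that a proper flat identifies at most one pair of points, whose interaction can then be handled by Fourier analysis. In Lemma~\ref{lem:monomial} it ensures that the same approximations are valid for $\E^\nu$ and for $\E^*$. Without it those two averages can really differ. For instance, two parallel sides of a square lie on the same line when $n=0$ and on different lines otherwise. Also, three points in a common proper flat can detect nilpotent structure that varies from one translate of the flat to another, and no single dilation removes such structure.

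We note one question that stays within the present hypothesis. The only use of the condition $P_i(0)=0$ is to make the configuration degenerate at $n=0$ and scale correctly under $n\mapsto rn$.

\begin{ques}
Does the conclusion of Corollary~\ref{cor:cases}(1) hold for any three distinct polynomials whose differences have a common root modulo every positive integer?
\end{ques}

\appendix

\section{Background on the inverse theorem}

We use the conventions of Green and Tao~\cite{GT} for filtered nilmanifolds, Mal'cev bases and complexity. In particular, a Lipschitz norm includes the supremum norm.

\begin{thm}[Leng, Sah and Sawhney, Theorem 1.2 of~\cite{LSS1}]\label{thm:LSS}
Let $0<\delta<1/2$, and let $f:[N]\to\bbC$ be $1$-bounded with $\|f\|_{U^{s+1}[N]}\geq\delta$. Then there are a nilmanifold $\mathsf{G}/\Gamma$ of degree $s$, dimension at most $d_0$ and complexity at most $M$, a polynomial sequence $g$ in $\mathsf{G}$, and an $M$-Lipschitz function $F$ such that
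\[\big|\E_{n\in[N]}f(n)\ol{F(g(n)\Gamma)}\big|\geq 1/M.\]
Here $d_0$ and $\log M$ are at most $(\log(2/\delta))^{O_s(1)}$. \qed
\end{thm}

We need a local consequence that respects the dilations $\nu(r)$. In one dimension, the partition of an interval into progressions on which a nilsequence is nearly constant is used in~\cite{LSS2}.

\begin{prop}\label{prop:tiling}
Fix $n\geq 1$ and $s\geq 2$, and put $\eta:=\exp(-(\log(2/\delta))^C)$. Let $L\geq\exp_3(C/\delta)$, and let $U:R^n\to[-1,1]$ be supported on $B_L$ and satisfy
\[\sum_{y\in R^n}\ \sum_{\bh\in(R^n)^s}\Delta_\bh U(y)\geq\delta L^{Dn(s+1)}.\]
Then there is a subdivision $(b,r)$, of a size $L'\geq L^\eta$ depending only on $L$ and $\delta$, such that $b+\nu(r)B_{L'}\subseteq B_L$ always, and
\[\E\big|\E_{y\in B_{L'}}U(b+\nu(r)y)\big|\geq\eta.\]
\end{prop}

\textbf{Proof}\quad All subdivisions in this proof will satisfy the containment condition. The map $y\mapsto\sum_iy_i(2L)^{i-1}$ is a Freiman isomorphism from $B_L$ onto a subset of $[(2L)^{Dn}]$ of density $2^{-Dn}$, so it preserves cubes. Theorem~\ref{thm:LSS} therefore gives a polynomial map $g:\bbZ^{Dn}\to\mathsf{G}$ such that $\chi(y):=F(g(y)\Gamma)$ satisfies $|\E_{B_L}U\ol{\chi}|\geq 1/M$.

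It suffices to find a subdivision on each of whose grids $\chi$ varies by at most $1/(4M)$. The required average is then at least $1/(2M^2)$.

\quad\textbf{Step 1}\quad Let $P$ be a real polynomial of degree less than $s$. We claim that there is a subdivision, of a size at least $L^c$ that does not depend on $P$, on each of whose grids $P=\gamma+\epsilon$. Here $\gamma$ and $\epsilon$ are polynomials of degree at most $\deg P$, $\gamma$ has integer coefficients, and $\epsilon$ stays within $L^{-c}$ of a constant in $[0,1]$.

Take a non-constant monomial $\theta y^I$ of $P$ of highest degree. The substitution $y\mapsto b+\nu(r)y$ turns its coefficient into $r^w\theta$, where $1\leq w\leq Ds$, independently of $b$. By the classical bound for small fractional parts~\cite{Sch}, there is an $r\leq L^{1/(4D)}$ with $\|r^w\theta\|_{\bbR/\bbZ}\ll L^{-c_1}$, for some $0<c_1\leq 1$.

Let the new size be $\lfloor L^{c_1/(4s)}\rfloor$, and choose $b$ uniformly subject to containment. On the new box this monomial is an integer multiple of $y^I$ plus a polynomial of size $O(L^{-c_1/2})$. Set both aside. They keep these properties under further subdivision, and what remains has fewer monomials of the highest degree. A bounded number of repetitions proves the claim. We pad with trivial steps to make their number the same for all $P$.

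\quad\textbf{Step 2}\quad Let $X_1,\ldots,X_{d_0}$ be the Mal'cev basis, and let $\mathsf{G}_{(m)}$ be the normal subgroup whose Lie algebra is spanned by $X_m,\ldots,X_{d_0}$. Suppose that on the current grid
\[g(y)\Gamma=\exp(\epsilon_1(y)X_1)\cdots\exp(\epsilon_{m-1}(y)X_{m-1})\,g_m(y)\Gamma,\]
where $g_m$ is a polynomial map with values in $\mathsf{G}_{(m)}$.

The image $P$ of $g_m$ in $\mathsf{G}_{(m)}/\mathsf{G}_{(m+1)}\cong\bbR$ is a polynomial, whose degree is at most the level of $X_m$ in the filtration. Apply Step 1 to write $P=\gamma_m+\epsilon_m$, and put
\[g_{m+1}:=\exp(-\epsilon_mX_m)\,g_m\exp(-\gamma_mX_m).\]
This takes values in $\mathsf{G}_{(m+1)}$. It is polynomial, because polynomial maps form a group~\cite{GT}. Since $\exp(\gamma_mX_m)\in\Gamma$, the displayed form persists with $m+1$ in place of $m$.

After $d_0$ steps the size is at least $L^{c^{d_0}}$. On each grid, $g(y)\Gamma$ is then represented by the point with Mal'cev coordinates $(\epsilon_m(y))_m\in[-1,2]^{d_0}$, and each coordinate varies by at most $2L^{-c^{d_0}}$. By the Baker--Campbell--Hausdorff formula, the map from these coordinates to $\mathsf{G}/\Gamma$ has Lipschitz constant at most $\exp((d_0M)^{O(1)})$ on that cube. So $\chi$ varies by at most $1/(4M)$ when $L\geq\exp_3(C/\delta)$. Padding with trivial steps makes the final size depend only on $L$ and $\delta$. \qed

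\parskip 0pt

\end{document}
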